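\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={165mm,250mm},centering]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Hyperbolicity of bases of symplectic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Shafarevich hyperbolicity does not depend on the integrability of the complex structure. A compact almost complex manifold is Kobayashi hyperbolic as soon as it carries a smooth pseudoholomorphic family whose relative canonical class contains a taming symplectic form. Over a curve of genus $g$, with $s$ nodal or semistable fibers allowed, we obtain $2g-2+s>0$. The fibers have arbitrary dimension and need not be K\"ahler. The proof replaces Hodge theory by Floer theory.
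\end{abstract}

\maketitle

\section{Introduction}

This paper extends hyperbolicity theorems for families of canonically polarized manifolds to symplectic geometry. Call a complex line bundle on an almost complex manifold $(X,J)$ \emph{positive} if its real first Chern class contains a symplectic form $\Omega$ which tames $J$, that is, $\Omega(v,Jv)>0$ for all $v\neq0$.

\begin{thmx}\label{A}
Let $f:(X,J)\to(Y,j)$ be a smooth pseudoholomorphic family (Definition~\ref{def:family}) over a compact almost complex manifold. Suppose that $K_{X/Y}$ is positive. Then
\begin{enumerate}
\item $Y$ is Kobayashi hyperbolic;
\item if $(Y,j)$ is a K\"ahler manifold, $K_Y$ is ample.
\end{enumerate}
\end{thmx}

An effectively parametrized holomorphic family of canonically polarized manifolds has positive $K_{X/Y}$, by Schumacher \cite{Sch12}. For such a family, Theorem~\ref{A}(i) is the compact case of the theorems of Viehweg--Zuo \cite{VZ03} and To--Yeung \cite{TY15}. These belong to a long line of work on Shafarevich's hyperbolicity conjecture, which includes \cite{Mig95,Kov96,Kov00,VZ01,PS17,CP19} and Deng's treatment of log Calabi--Yau pairs \cite{Den19}. The proofs iterate the Kodaira--Spencer map and conclude by a vanishing theorem or by the curvature of Hodge-type bundles. These tools are not available in Theorem~\ref{A}, where a fiber need not even be homotopy equivalent to a compact K\"ahler manifold (Remark~\ref{rem:examples}).

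We deduce Theorem~\ref{A}(i) from an isoperimetric inequality for Hamiltonian fibrations, Theorem~\ref{thm:iso}, which takes the place of the Viehweg--Zuo Higgs bundle. Part (ii) then follows from the recent proof of Kobayashi's ampleness conjecture \cite{OAI26}. That preprint is used only for the ampleness assertions in Theorems~\ref{A} and \ref{C}.

Over a curve we can allow degenerations, and we obtain Shafarevich's inequality.

\begin{thmx}\label{B}
Let $f:(X,J)\to\Sigma$ be a pseudoholomorphic family over a compact Riemann surface of genus $g$, and let $\Omega$ be a symplectic form taming $J$. Suppose that $f$ has $s$ singular fibers, each nodal or semistable (Definition~\ref{def:family}), and that
\begin{equation}\label{eq:class}
c_1(K_{X/\Sigma})=[\Omega]+\sum_i a_i[E_i],
\end{equation}
where $a_i\geqslant0$ and the $E_i$ are the components of the semistable fibers. Then
\[2g-2+s>0.\]
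\end{thmx}

Theorem~\ref{B} contains Kov\'acs' theorem \cite{Kov00} on algebraic families of canonically polarized manifolds. It also applies, in every dimension, to symplectic Lefschetz fibrations whose symplectic form represents $K_{X/\Sigma}$. Both points are explained in Remark~\ref{rem:examples}.

The same method restricts the symplectic analogues of manifolds with ample canonical bundle.

\begin{thmx}\label{C}
Let $(X,\Omega)$ be a closed connected symplectic manifold of dimension $2N>0$ with $c_1(K_X)=[\Omega]$, and let $J$ be any almost complex structure tamed by $\Omega$.
\begin{enumerate}
\item For all closed real one-forms $\alpha,\beta$, the form $\alpha\wedge\beta\wedge\Omega^{N-1}$ has a zero. In particular, $X$ has no submersion onto the two-torus with symplectic fibers, and every closed $(1,0)$-form on $(X,J)$ has a zero.
\item If $(X,J)\to Y$ is a smooth pseudoholomorphic family over a projective manifold, then $K_Y$ is nef. If $K_Y$ is semi-ample, it is ample.
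\end{enumerate}
\end{thmx}

When $(X,J)$ is projective, the vanishing of holomorphic one-forms is due to Zhang \cite{Zha97} for ample $K_X$, and to Popa--Schnell \cite{PS14} for all varieties of general type. Part (ii) is a counterpart of their descent theorem for smooth morphisms \cite{PS23}.

Outside the holomorphic category, two cases follow from earlier work:
\begin{itemize}
\item Theorem~\ref{A}(i) for fibers of real dimension two, from the boundedness of the first Miller--Morita--Mumford class \cite{Mor87};
\item Theorem~\ref{B} for $g=s=0$, from Seidel's theorem on sections of Hamiltonian fibrations over the sphere \cite{Sei97}; see also \cite{McD10}.
\end{itemize}
To our knowledge the general statements are new, already for smooth fibrations over the torus.

Here is the idea of the proof. The form $\Omega$ defines a connection on $X\to Y$, whose curvature is positive along complex lines. The holonomy around a pseudoholomorphic disc of area $A$ is therefore generated by a Hamiltonian bounded below by a multiple of $A$. Floer theory supplies a closed orbit of at least this action whose Conley--Zehnder index is bounded. Since $[\Omega]=c_1(K_{X/Y})$, a combination of action and index measures the rotation of the linearized holonomy against a fixed connection on $K_{X/Y}$. This rotation is at most proportional to the length of the boundary of the disc. We obtain a linear isoperimetric inequality, which excludes entire curves. Near a singular fiber the estimate is not uniform, but we show that the rotation there has a favorable sign.

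Several ingredients are borrowed. The link between curvature of Hamiltonian connections and Hofer geometry goes back to Polterovich \cite{Pol96} and Entov \cite{Ent01}. The combination of action and index is, up to a bounded error, the augmented action of Ginzburg--G\"urel \cite{GG09}. Playing a Floer-theoretic lower bound for the action against a geometric upper bound is the strategy of \cite{Pol02}.

\section{Rotation along horizontal paths}

We first fix the terminology.

\begin{dfn}\label{def:family}
\leavevmode
\begin{enumerate}
\item A \emph{pseudoholomorphic family} is a proper surjective map $f:(X,J)\to(Y,j)$ of connected almost complex manifolds, with $df\circ J=j\circ df$ and connected fibers, such that $\dim_\R Y>0$ and $\dim_\R X-\dim_\R Y=2n>0$. We put $K_{X/Y}=K_X\otimes f^*K_Y^{-1}$. The family is \emph{smooth} if $f$ is a submersion.
\item Let $Y$ be a Riemann surface and let $\Omega$ tame $J$. A singular fiber is \emph{nodal} if, near each of its critical points, $J$ is integrable, $\Omega$ is K\"ahler, and the critical point is nondegenerate. It is \emph{semistable} if $J$ is integrable and $\Omega$ is K\"ahler near the fiber, and the fiber is a reduced simple normal crossing divisor.
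\item A \emph{canonical fibration} is a proper submersion $f:X\to Y$ of manifolds, with connected fibers of dimension $2n$, together with
\begin{itemize}
\item a closed two-form $\Omega$ which is nondegenerate on $V:=\ker df$;
\item a complex structure on the bundle $V$ compatible with $\Omega$;
\item a connection $\nabla$ on $\det_\C V$ with curvature $2\pi i\,\Omega$.
\end{itemize}
\end{enumerate}
\end{dfn}

The connection in (iii) exists precisely when $c_1(V)=-[\Omega]$. Canonical fibrations pull back under smooth maps. Recall that a tame complex structure on $V$ can be deformed, through tame ones, to a compatible one, without changing it where it is already compatible. For a smooth pseudoholomorphic family with a taming form we may therefore identify $\det_\C V$ with $K_{X/Y}^{-1}$.

In a canonical fibration, the $\Omega$-orthogonal complement of $V$ is an Ehresmann connection whose parallel transports are symplectomorphisms. We write $v^\sharp$ for the horizontal lift of $v\in TY$. Let $\gamma:[0,1]\to Y$ be piecewise smooth, let $x\in X_{\gamma(0)}$, and let $\Lambda\subset V_x$ be a Lagrangian subspace with basis $e_1,\dots,e_n$. Denote by $x(t)$ the horizontal lift of $\gamma$ starting at $x$, and by $\Phi_t:V_x\to V_{x(t)}$ the differential of parallel transport. Lagrangian subspaces are totally real, so
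\[\delta(t):=\Phi_te_1\wedge\dots\wedge\Phi_te_n\in{\det}_\C V_{x(t)}\]
never vanishes. We define the \emph{rotation}
\begin{equation}\label{eq:rot}
\rot(\gamma,\Lambda):=\frac1{2\pi}\int_0^1\Ima\frac{\nabla_t\delta}{\delta}\,dt .
\end{equation}
It does not depend on the basis. It is additive under concatenation and changes sign under reversal, provided $\Lambda$ is carried along by $\Phi_t$. The integrand is a continuous function of $\Phi_t\Lambda$ and $\dot\gamma(t)$, linear in the latter. So, for a Riemannian metric on $Y$ and a compact set $Z\subset X$, there is a constant $C_Z$ such that
\begin{equation}\label{eq:lip}
|\rot(\gamma,\Lambda)|\leqslant C_Z\operatorname{length}(\gamma)\qquad\text{whenever $x(t)$ stays in $Z$.}
\end{equation}

We need two facts of linear algebra. Let $A(t)$ be a path in $\Sp(2n,\R)$ starting at the identity, and let $\Lambda\subset\C^n$ be Lagrangian with basis $e_1,\dots,e_n$. Write $2\pi\rho(A,\Lambda)$ for the total change of $\arg\det_\C(A(t)e_1,\dots,A(t)e_n)$.

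\begin{lem}\label{lem:linear}
\leavevmode
\begin{enumerate}
\item For any two Lagrangian subspaces, $|\rho(A,\Lambda)-\rho(A,\Lambda')|\leqslant n/2$. Consequently $|\rot(\gamma,\Lambda)-\rot(\gamma,\Lambda')|\leqslant n/2$ for $\Lambda,\Lambda'\subset V_x$.
\item If $A$ has nondegenerate endpoint and Conley--Zehnder index $\pm n$, then $|\rho(A,\Lambda)|\leqslant 2n$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Az=Pz+Q\bar z$. As $A$ is symplectic, $P$ is invertible and $\|P^{-1}Q\|<1$. If $\Lambda=U\R^n$ with $U$ unitary, the determinant in question is
\[\det(PU+Q\bar U)=\det P\cdot\det\bigl(1+P^{-1}Q\bar UU^{-1}\bigr)\cdot\det U.\]
The middle matrix has all its eigenvalues in the right half-plane. Its determinant thus has a continuous argument which starts at $0$ and stays in $(-n\pi/2,n\pi/2)$. This proves the first inequality. The second follows by trivializing $V$ unitarily along $x(t)$.

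Since $\rho(AB,\Lambda)=\rho(A,B(1)\Lambda)+\rho(B,\Lambda)$, part (i) shows that $\rho(\cdot,\Lambda)$ is a quasimorphism of defect at most $n/2$ on the universal cover of $\Sp(2n,\R)$. It is therefore within $n/2$ of its homogenization. By Barge--Ghys \cite{BG92}, the homogenization is half of the mean index, up to the sign convention. The mean index differs from the Conley--Zehnder index by at most $n$ \cite{SZ92}. Hence $|\rho(A,\Lambda)|\leqslant n+n/2$.
\end{proof}

We now place ourselves in the situation of Theorem~\ref{B}. Choose smooth unitary connections $\nabla_i$ on the line bundles $\mathcal O(E_i)$, with Chern forms $\Theta_i$. If $s_i$ is the canonical section, then $\beta_i:=\frac1{2\pi}\Ima(\nabla_is_i/s_i)$ satisfies $d\beta_i=-\Theta_i$ away from $E_i$. By \eqref{eq:class}, the bundle $K_{X/\Sigma}^{-1}$ has a smooth connection $\nabla^0$ on all of $X$ with curvature $2\pi i(\Omega+\sum a_i\Theta_i)$. The connection
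\begin{equation}\label{eq:conn}
\nabla:=\nabla^0+2\pi i\sum_ia_i\beta_i
\end{equation}
makes the union of the smooth fibers a canonical fibration.

Fix a point of $\Sigma$ and a holomorphic coordinate $t$ centered there. Let $\gamma_r^k$ be the loop $t=re^{i\tau}$, $0\leqslant\tau\leqslant2\pi k$. The main result of this section says that the rotation along these loops is almost nonnegative.

\begin{thm}\label{thm:deg}
Let $\varepsilon>0$. One can add to $\Omega$ an exact form, supported in a prescribed neighborhood of the fiber $X_0=\{t=0\}$, so that the hypotheses of Theorem~\ref{B} still hold and the following is true. For any connection \eqref{eq:conn} and all sufficiently small $r>0$, there is a constant $C$ such that
\begin{equation}\label{eq:oneside}
\rot(\gamma_r^k,\Lambda)\geqslant-\varepsilon k-C\qquad\text{for all $k\geqslant1$ and all $\Lambda$.}
\end{equation}
\end{thm}

\begin{proof}
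If $X_0$ is smooth, \eqref{eq:lip} gives $|\rot(\gamma_r^k,\Lambda)|=O(kr)$, which suffices.

\medskip
\noindent\emph{The nodal case.} At each node choose holomorphic coordinates with $t=z_0^2+\dots+z_n^2$. After subtracting a pluriharmonic function, a local potential $\varphi$ of $\Omega$ satisfies $\varphi(0)=0$ and $\varphi\geqslant2b|z|^2$ for some $b>0$. Replace $\varphi$ by a regularized maximum of $\varphi$ and $b|z|^2+b'$, with $b'>0$ small. This changes $\Omega$ by an exact form supported near the node, keeps it K\"ahler there, and makes it a constant multiple of the standard form on a closed ball $B$ centered at the node.

On $B$ the horizontal lifts of $\gamma_r^k$ solve
\begin{equation}\label{eq:flow}
\dot z=\frac{i\,t\,\bar z}{2|z|^2},
\end{equation}
and $|z|$ is constant along solutions. A horizontal lift therefore either stays in one of the balls or avoids all of them. In the second case, $|\rot(\gamma_r^k,\Lambda)|=O(kr)$ as in \eqref{eq:lip}, because $f$ is a submersion near the compact part of $X_0$ outside the open balls.

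Consider a lift inside $B$. The bundle $K_{X/\Sigma}$ has the smooth frame $\nu=dz_0\wedge\dots\wedge dz_n/dt$, in which the connection form of $\nabla$ is bounded. Since $|z|^2\geqslant r$, the speed of the lift is at most $\sqrt r/2$. Thus $2\pi\rot(\gamma_r^k,\Lambda)$ is the total change of $\arg\nu(\delta)$, up to $O(k\sqrt r)$.

Both \eqref{eq:flow} and $\nu$ are invariant under $\mathrm{SO}(n+1)$, so we may assume that the lift lies in $\C^2\times\{0\}$. Let $w$ be the vector field generating the rotations of $(z_0,z_1)$. Take $\Lambda=\R w\oplus\R^{n-1}$. The linearized flow preserves $w$, and acts on each of the last $n-1$ coordinates by
\[\dot\zeta=i\lambda e^{i\tau}\bar\zeta,\qquad \lambda:=\frac{r}{2|z|^2}\in(0,\tfrac12].\]
The form $dz_0\wedge dz_1/dt$ is a nonzero constant on $w$. So $\nu(\delta)$ is a constant multiple of $\zeta^{n-1}$, where $\zeta(0)=1$. Put $\phi=\arg\zeta$ and $\psi=\tau-2\phi$. Then $\dot\phi=\lambda\cos\psi$, whence
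\[\frac d{d\tau}(\phi-\lambda\sin\psi)=2\lambda^2\cos^2\psi\geqslant0.\]
The total change of $\phi$ is thus at least $-1$. By Lemma~\ref{lem:linear}(i), for every $\Lambda$ we get $\rot(\gamma_r^k,\Lambda)\geqslant-n-O(k\sqrt r)$. This proves \eqref{eq:oneside}.

\medskip
\noindent\emph{The semistable case.} Put $c=n/2+1+\sum a_i$, and fix an integer $k_0\geqslant c/\varepsilon$. By additivity and \eqref{eq:lip}, it is enough to arrange that
\begin{equation}\label{eq:block}
\rot(\gamma_r^{k_0},\Lambda)\geqslant-c\qquad\text{for all small $r$ and all $\Lambda$.}
\end{equation}
Let $\eta>0$ be a small number, to be chosen in terms of $n$ and $k_0$ only.

\smallskip
\noindent\emph{Step 1. We make the components of $X_0$ almost orthogonal.} In this step the sums run over the components $E_i$ of $X_0$, and $\nabla_i$ is the Chern connection of a Hermitian metric near $X_0$. Let $\chi(t)$ be a cutoff function with small support, equal to $1$ near $0$. Set
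\[\Omega_h=\Omega+b\sum_i\sqrt{-1}\,\partial\bar\partial\bigl(\chi\log(\|s_i\|^2+h^2)\bigr),\qquad 0<h\leqslant1.\]
Each summand is bounded below uniformly in $h$. Fix $b>0$ so small that $\Omega_h$ is K\"ahler on the support of $\chi$ for every $h$. Decreasing $b$ if needed, the metric along $X_0$ has the form
\[g_h+\sum_iM_i\|\nabla_is_i\|^2,\qquad M_i=\frac{bh^2}{(\|s_i\|^2+h^2)^2},\]
where $g_h$ is uniformly equivalent to a fixed metric.

We claim that, for $p\in X_0$, the covectors $\nabla_is_i(p)$ with $p\in E_i$ become orthogonal as $h\to0$, uniformly in $p$. It suffices to check this along sequences $h\to0$, $p\to p_0$. If $p_0\notin E_i$, then $M_i\to0$. The $\nabla_is_i$ with $p_0\in E_i$ are linearly independent near $p_0$; complete them to a coframe. In this coframe the matrix of the metric is $M+O(1)$, with $M$ diagonal and nonnegative, and it is bounded below by a fixed positive multiple of $1+M$. Multiply it on both sides by $(1+M)^{-1/2}$. The resulting matrix and its inverse are bounded. If $p\in E_i$, then $M_i=b/h^2\to\infty$, so the $i$-th row and column converge to those of the identity. The same is then true for the inverse, which proves the claim.

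Fix $h$ small and replace $\Omega$ by $\Omega_h$. Every point of $X_0$ is now the center of a holomorphic chart in which $t$ is a constant multiple of $z_1\cdots z_l$ and the matrix $G$ of the metric satisfies $\|G-1\|\leqslant\eta$.

\smallskip
\noindent\emph{Step 2. We compare with the flat model.} In such a chart let
\[\xi=(1/z_1,\dots,1/z_l,0,\dots,0)\]
be the coefficient vector of $dt/t$. After shrinking the chart we may assume that $|dG|\leqslant\eta|\xi|$. Let $v$ be the horizontal lift of $\partial_\tau$, and let $v_0=i\bar\xi/|\xi|^2$ be the horizontal lift for the flat metric. The field $v$ is a smooth function of $G$ and $\xi\ne0$, homogeneous of degree $-1$ in $\xi$. Also $|D\xi|\leqslant|\xi|^2$. Hence
\[|v-v_0|\leqslant C_n\eta/|\xi|,\qquad |Dv-Dv_0|\leqslant C_n\eta,\]
where $D$ is the derivative in the coordinates $z$.

As $1/|\xi|\leqslant|z_i|$ for $i\leqslant l$, the two fields are also $O(\eta)$-close in the coordinates $\log z_1,\dots,\log z_l$. The functions $(v_0)_i/z_i$, $\xi/|\xi|$ and $Dv_0$ are smooth and homogeneous of degree zero in $\xi$. They are therefore bounded and Lipschitz in the logarithmic coordinates, with constants depending only on $n$. By Gronwall's lemma, along trajectories of $v$ and $v_0$ with the same initial point, the functions $\log z_i$, the directions $\xi/|\xi|$ and the linearized flows differ by at most $C(n,k_0)\eta$ for $0\leqslant\tau\leqslant2\pi k_0$. Both speeds are $O(1/|\xi|)=O(r^{1/l})$. So, for small $r$, trajectories starting in a slightly smaller chart stay in the chart during this time.

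The flow of $v_0$ is given by
\[\dot z_i=\sqrt{-1}\,\frac{|\xi_i|^2}{|\xi|^2}\,z_i\quad(i\leqslant l),\qquad \dot z_i=0\quad(i>l).\]
Each $\arg z_i$ with $i\leqslant l$ is nondecreasing. This flow commutes with the compact torus of dimension $l-1$ preserving $z_1\cdots z_l$, and with real translations of the other coordinates. The generators of these actions span a Lagrangian subspace $\Lambda_0\subset V$ for the flat form, and $\nu=dz_1\wedge\dots\wedge dz_{n+1}/dt$ is constant on them. Thus $\arg\nu(\delta)$ is constant when $\Lambda_0$ is transported by $v_0$.

Choose an $\Omega$-Lagrangian subspace $\Lambda$ with a basis $O(\eta)$-close to an orthonormal basis of $\Lambda_0$. For vertical vectors we have, up to an additive constant,
\[\arg\nu(e_1,\dots,e_n)=\arg\det(\bar\xi/|\xi|,e_1,\dots,e_n)-\arg t.\]
Along the flat trajectory the modulus of this determinant is bounded below in terms of $n$ and $k_0$. If $\eta$ is small, then along the true trajectory the total change of $\arg\nu(\delta)$ is at least $-1$, and so is that of each $\arg z_i$ with $i\leqslant l$.

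Finally, $\beta_i$ is $\frac1{2\pi}d\arg z_i$ plus a smooth form if $E_i=\{z_i=0\}$, and is smooth if $E_i$ misses the chart. The integrals of these smooth forms, and of the connection form of $\nabla^0$, tend to zero with $r$. By \eqref{eq:conn}, $\rot(\gamma_r^{k_0},\Lambda)\geqslant-1-\sum a_i$ for small $r$. Lemma~\ref{lem:linear}(i) and a finite cover of $X_0$ by the smaller charts give \eqref{eq:block}.
\end{proof}

\begin{rem}\label{rem:examples}
\leavevmode
\begin{enumerate}
\item Let $f:(X,\Omega)\to\Sigma$ be a Lefschetz fibration of a closed connected symplectic manifold, with connected symplectic fibers, such that $\Omega$ is K\"ahler in the complex charts at the critical points. Orient $\Sigma$ by the restriction of $\Omega$ to the horizontal spaces. Take the sum of a compatible complex structure on $V$ and the pull-back of a complex structure on $\Sigma$, both standard near the critical points. This gives a tame $J$ for which $f$ is pseudoholomorphic with nodal singular fibers. The case without critical points is included.

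\item Consider a non-isotrivial smooth algebraic family of canonically polarized manifolds over a curve. After a base change it has a stable model $X^c\to\Sigma$, and a semistable model $\pi:X\to X^c$ obtained by blowing up an ideal supported in the singular fibers. Over $\C^*$ the base change can be taken to be $t\mapsto t^m$. The direct images of high multiples of $K_{X^c/\Sigma}$ are ample (see \cite{Kol87} and \cite[\S3]{VZ01}), so $K_{X^c/\Sigma}$ is ample. Hence $\pi^*K_{X^c/\Sigma}$ minus a suitable small effective combination of the $E_i$ is a K\"ahler class. Since $X^c$ has canonical singularities, \eqref{eq:class} holds. Theorem~\ref{B} thus excludes such families over $\C^*$ and over elliptic curves.

\item Let $S\to\Sigma$ be a Kodaira fibration, and let $(M,\omega)$ be any closed connected symplectic manifold with $c_1(K_M)=[\omega]$. Then $S\times M\to\Sigma$ has positive relative canonical bundle. For $M$ one can take a Donaldson hypersurface of high degree \cite{Don96} in the twistor space of a closed oriented real hyperbolic manifold of even dimension at least four \cite{FP10}. Its fundamental group is not K\"ahler \cite{CT89}.
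\end{enumerate}
\end{rem}

\section{The isoperimetric inequality}

Let $f:X\to Y$ be a canonical fibration. Let $u:Q\to Y$ be a smooth map from a rectangle with coordinates $(\sigma,\tau)$. We measure the curvature along $u$ by
\[m_u(\sigma,\tau):=\min_{X_{u(\sigma,\tau)}}\Omega\bigl((\partial_\sigma u)^\sharp,(\partial_\tau u)^\sharp\bigr).\]
Write $\partial u$ for the boundary loop, traversed counterclockwise from the lower left corner $q_0$. All our theorems rest on the following inequality.

\begin{thm}\label{thm:iso}
There are a point $x\in X_{u(q_0)}$ and a Lagrangian subspace $\Lambda\subset V_x$ such that
\[\int_Qm_u\,d\sigma\,d\tau\leqslant\rot(\partial u,\Lambda)+2n.\]
\end{thm}

We postpone its proof and derive the results of the introduction. Fix a Hermitian metric on the almost complex manifold $Y$. For a pseudoholomorphic map $h:\C\to Y$, let $A(r)$ be the area of $h$ on the disc $D_r$ of radius $r$, and $L(r)$ the length of $h$ on $\partial D_r$.

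\begin{cor}\label{cor:iso}
Let $f:(X,J)\to(Y,j)$ be a smooth pseudoholomorphic family with $Y$ compact. Suppose that $c_1(K_{X/Y})=[\Omega+f^*\vartheta]$, where $\Omega$ is a symplectic form taming $J$ and $\vartheta$ is a closed two-form on $Y$. Then there are $c,C>0$ such that every pseudoholomorphic $h:\C\to Y$ satisfies
\begin{equation}\label{eq:iso}
cA(r)+\int_{D_r}h^*\vartheta\leqslant CL(r)\qquad\text{for all } r>0.
\end{equation}
\end{cor}

\begin{proof}
Let $v\in TY$ be nonzero. At each point of the fiber, $V$ and $df^{-1}(\C v)$ are $J$-complex subspaces tamed by $\Omega$. So $\Omega^n$ and $\Omega^{n+1}$ are positive on them for the complex orientations. It follows that $\Omega(v^\sharp,(jv)^\sharp)>0$. By compactness,
\begin{equation}\label{eq:positive}
\Omega\bigl(v^\sharp,(jv)^\sharp\bigr)\geqslant c|v|^2 .
\end{equation}
The form $\Omega+f^*\vartheta$ makes $f$ a canonical fibration, with the same horizontal spaces as $\Omega$. Apply Theorem~\ref{thm:iso} to $u(\sigma,\tau)=h(\sigma e^{i\tau})$ on $[0,r]\times[0,2\pi k]$. Using \eqref{eq:positive} and \eqref{eq:lip}, we get
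\[k\Bigl(cA(r)+\int_{D_r}h^*\vartheta\Bigr)\leqslant C\bigl(kL(r)+2\operatorname{length}(h|_{[0,r]})\bigr)+2n.\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

We also use Ahlfors' observation that
\begin{equation}\label{eq:ahlfors}
\text{if $A(r)\leqslant C L(r)$ for all $r$, then $h$ is constant.}
\end{equation}
Indeed, the Cauchy--Schwarz inequality gives $L(r)^2\leqslant2\pi rA'(r)$. If $h$ were nonconstant, we would have $(-1/A)'\geqslant1/(2\pi C^2r)$ for large $r$. This is impossible, since $-1/A$ is bounded above.

\begin{proof}[Proof of Theorem~\ref{A}]
By Corollary~\ref{cor:iso} with $\vartheta=0$ and by \eqref{eq:ahlfors}, every pseudoholomorphic map $\C\to Y$ is constant. A compact almost complex manifold with this property is Kobayashi hyperbolic, by the almost complex version of Brody's theorem \cite{KO99}. A compact K\"ahler manifold with this property has ample canonical bundle \cite{OAI26}.
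\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Theorem~\ref{A}(i) excludes the case $g=1$, $s=0$. It remains to exclude the case where $\Sigma=\Pb^1$ and all critical values lie in $\{0,\infty\}$.

Let $u(\sigma,\tau)=e^{\sigma+i\tau}$. The argument for \eqref{eq:positive} shows that $m_u>0$ for any taming form. Put
\[a:=\int_0^{2\pi}\!\!\int_{-1}^1m_u\,d\sigma\,d\tau>0.\]
Apply Theorem~\ref{thm:deg} with $\varepsilon=a/4$ at $0$ and at $\infty$, using the coordinates $t$ and $1/t$. We leave $\Omega$ unchanged over $e^{-1}\leqslant|t|\leqslant e$, so $a$ does not change. Choose a connection \eqref{eq:conn}, and fix $r<e^{-1}$ small enough for both points.

Consider the rectangle $Q_k=[\log r,-\log r]\times[0,2\pi k]$. The integral of $m_u$ over it is at least $ka$. Its bottom and top sides map to a fixed segment in $\C^*$, so by \eqref{eq:lip} their rotations are bounded independently of $k$. Its left side winds $k$ times \emph{clockwise} around $0$, and its right side winds $k$ times clockwise around $\infty$. By \eqref{eq:oneside} and reversal, each of them has rotation at most $\varepsilon k+C$, whatever the initial point and Lagrangian subspace. Theorem~\ref{thm:iso} now gives
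\[ka\leqslant ka/2+C'\]
with $C'$ independent of $k$. This is absurd for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
(i) Suppose that $\alpha\wedge\beta\wedge\Omega^{N-1}$ has no zero. This condition is open in $(\alpha,\beta)$. After a small perturbation by closed forms and a rescaling, we may assume that $\alpha$ and $\beta$ have integral periods. They define a submersion $f:X\to\R^2/\mathbb Z^2$, and $\Omega$ is nondegenerate on $\ker\alpha\cap\ker\beta=\ker df$. Replacing the target by a finite cover, we may assume that the fibers are connected. If $N=1$, then $X$ is a torus, which contradicts $c_1(K_X)=[\Omega]$. If $N>1$, Remark~\ref{rem:examples}(i) makes $f$ a smooth pseudoholomorphic family over an elliptic curve, and $K_{X/Y}=K_X$ is positive. This contradicts Theorem~\ref{A}(i).

If $\theta$ were a closed $(1,0)$-form without zeros, its kernel would be a $J$-complex hyperplane field, hence symplectic. Then $\Rea\theta\wedge\Ima\theta\wedge\Omega^{N-1}$ would have no zero.

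(ii) Let $\kappa$ be a closed form representing $c_1(K_Y)$. Corollary~\ref{cor:iso} with $\vartheta=-\kappa$ gives
\begin{equation}\label{eq:descent}
\int_{D_r}h^*\kappa\geqslant cA(r)-CL(r).
\end{equation}
If $h$ parametrizes a rational curve, then $L(r)\to0$ as $r\to\infty$. So $K_Y$ has positive degree on every rational curve, and it is nef by Mori's cone theorem.

Suppose that $K_Y$ is semi-ample, and let $Y\to W$ be the associated morphism with connected fibers. If it is birational but not an isomorphism, it contracts a rational curve \cite{Kaw91}, which we have just excluded. If it is not birational, a general fiber $Z$ is a projective manifold of positive dimension with $K_Z=K_Y|_Z\equiv0$. By \cite{OAI26} there is a nonconstant entire curve $h:\C\to Z$. As $\kappa|_Z$ is exact, the left side of \eqref{eq:descent} is $O(L(r))$, contradicting \eqref{eq:ahlfors}. Hence $Y\simeq W$ and $K_Y$ is ample.
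\end{proof}

It remains to prove Theorem~\ref{thm:iso}. Our only input from Floer theory is the following standard result.

\begin{thm}[\cite{Sch00,Oh05,Ush08,FOOO19}]\label{thm:floer}
Let $(F,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Let $H_\sigma$, $0\leqslant\sigma\leqslant1$, be a Hamiltonian with nondegenerate time-one map, where $\iota_{X_H}\omega=-dH$. Then there are a closed orbit $y:[0,1]\to F$ and a disc $w$ bounded by $y$ such that $(y,w)$ has Conley--Zehnder index $\pm n$ and
\[\int_0^1H_\sigma(y(\sigma))\,d\sigma-\int w^*\omega\;\geqslant\;\int_0^1\min_FH_\sigma\,d\sigma .\]
\end{thm}

The left side is the spectral invariant of the fundamental class of $F$. The statement combines its spectrality and its Lipschitz property; the sign of the index is a matter of convention. We use it only when $c_1(TF)=-[\omega]$, and for this case the two properties are also collected in \cite[\S2]{Sun24}.

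\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Pull the fibration back by $u$ and rescale, so that $Y=Q=[0,1]^2$. Let $(F,\omega)$ be the fiber over $q_0=(0,0)$. Identify $X$ with $Q\times F$ by parallel transport, first along the bottom side and then along the segments $\sigma=\mathrm{const}$. Then $\partial_\tau$ is horizontal, and
\[\iota_{\partial_\tau}\Omega=-R\,d\sigma,\qquad R:=\Omega(\partial_\sigma^\sharp,\partial_\tau^\sharp).\]
Put $H(\sigma,\tau,x)=\int_0^\tau R(\sigma,\tau',x)\,d\tau'$. The closed form $\Omega+d(H\,d\sigma)$ is annihilated by $\iota_{\partial_\tau}$. It is therefore pulled back from $\{\tau=0\}$, where it equals $\omega$. Thus
\begin{equation}\label{eq:normal}
\Omega=\omega-d(H\,d\sigma).
\end{equation}
Parallel transport is the identity along the bottom, left and right sides. Along the top side, in the direction of increasing $\sigma$, it is the Hamiltonian flow of $H_\sigma:=H(\sigma,1,\cdot)$. Moreover
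\begin{equation}\label{eq:min}
\int_0^1\min_FH_\sigma\,d\sigma\geqslant\int_Qm_u\,d\sigma\,d\tau.
\end{equation}

We may assume that the time-one map is nondegenerate. To see this, replace $H$ by $H+\tau G$ and $\nabla$ by $\nabla-2\pi i\,\tau G\,d\sigma$, where $G(\sigma,x)$ is generic and $C^2$-small. The result is again a canonical fibration of the form \eqref{eq:normal}. Both sides of the desired inequality depend continuously on $G$ and $\Lambda$, and the Lagrangian Grassmannian bundle of $F$ is compact. So we can let $G\to0$.

Let $(y,w)$ be given by Theorem~\ref{thm:floer}, and put $x=y(0)$. The horizontal lift of $\partial Q$ starting at $x$ is closed: it is constant on three sides and follows $y$ backwards on the top side. The disc $w$, with its orientation reversed, extends this lift to a section $S:Q\to Q\times F$. By \eqref{eq:normal}, Stokes' formula and \eqref{eq:min},
\begin{equation}\label{eq:action}
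\int_QS^*\Omega=\int_0^1H_\sigma(y(\sigma))\,d\sigma-\int w^*\omega\geqslant\int_Qm_u\,d\sigma\,d\tau.
\end{equation}

Choose a unitary trivialization of $S^*V$ over $Q$. In the induced frame of $\det_\C V$ we have $\nabla=d+2\pi i\,\theta$, where $d\theta=S^*\Omega$. The linearized parallel transport around $\partial Q$ becomes a path $A$ in $\Sp(2n,\R)$. Up to homotopy and conjugation, it is the inverse of the linearized flow along $y$ in the trivialization given by $w$. So its Conley--Zehnder index is $\pm n$. For any Lagrangian $\Lambda\subset V_x$, formula \eqref{eq:rot} and Lemma~\ref{lem:linear}(ii) give
\[\rot(\partial u,\Lambda)=\rho(A,\Lambda)+\Rea\int_{\partial Q}\theta\geqslant-2n+\int_QS^*\Omega.\]
Together with \eqref{eq:action}, this proves the theorem.
\end{proof}

\begin{rem}
The method has limits. We treat singular fibers only over curves, and we allow no horizontal boundary divisor, so the log Calabi--Yau theorem of \cite{Den19} is not recovered. Also, Theorem~\ref{thm:iso} concerns discs. We have no analogue for surfaces with handles, and we do not obtain the exponential growth of fundamental groups predicted by L\"u--Sun--Zuo \cite{LSZ21}.
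\end{rem}

\end{document}
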